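\documentclass{article} \textheight8.5in \textwidth6.5in
\oddsidemargin0in \usepackage{amsmath,amssymb}
\begin{document}
\newtheorem{lem}{Lemma} \newtheorem{thr}{Theorem} \newtheorem{fact}{Fact}
\newcommand{\edf}{\stackrel{\rm def}{=}} \newcommand{\F}{\mathbb F}
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{Probabilistic Complexity of Functions:\\
Derandomization and Compression from One-Way Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
  \maketitle

\begin{abstract}
If one-way functions exist, coins save almost no time on random inputs. We show
that a probabilistic algorithm with a polynomial time bound $T(n)$ can then be
replaced by a deterministic one that takes time $T(n)n^\varepsilon$ and errs on
a vanishing fraction of the inputs of each length. Any inverse polynomial
fraction is achieved in polynomial time. As a result, the Compression Theorem
extends to probabilistic time, on almost all inputs. Bounded-error time also has
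a strict hierarchy, with no advice and no promise. For the hierarchy it is enough
that some problem with a statistical zero-knowledge proof lie outside BPP.

One-way functions alone were known to give a subexponential simulation [Yao 82,
H\aa stad et al.\ 99]. Polynomial time on average was derived from the
assumed hardness of functions in P [Goldreich Wigderson 02, Kinne et al.\ 12,
Chen Rothblum Tell 22]. The overhead $n^\varepsilon$ was derived from one-way
functions {\em together with} a second hardness assumption [Chen Tell 21a, 21b,
Ball Chen Tell 25]. We remove the second assumption for uniformly distributed
inputs; those papers also treat all samplable distributions. The known
unconditional hierarchies for probabilistic time need advice, a promise, or
errors on some inputs [Barak 02, Fortnow Santhanam 04, van Melkebeek Pervyshev
07, He 25], or else a gap with an exponential iterate [Karpinski Verbeek 87].

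The proof combines several known ideas. Learning a self-reducible function
level by level is due to [Impagliazzo Wigderson 01, Trevisan Vadhan 07]. Using
the last level within reach as a source of hardness is close to [Lu Oliveira
Santhanam 21, Chen et al.\ 23]. Taking seeds from the input comes from
[Goldreich Wigderson 02, Kinne et al.\ 12], and shortening the coins first by a
cryptographic generator from [Chen Tell 21a]. The new step is to run the learner
itself on a seed taken from the input.
\end{abstract}

\section*{Some Remarks}

All possible space complexities of functions are described in [Levin 96]. That
description grows out of the Compression Theorem [Rabin 59, Blum 67]: every
constructible bound is the complexity of some predicate. For probabilistic time
even the crudest form of this is open, namely that polynomial time is stronger
than linear time (see [Lu Oliveira Santhanam 21]). To contradict a probabilistic
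machine one must decide whether it accepts with probability above $1/2$. Sampling
gives no stable answer when that probability is near $1/2$. We shall
estimate it deterministically.

Our algorithms are multitape Turing Machines, possibly with fair coins. The
length of the input $x$ is $n$. A {\em bound} is a function $T(x)$, computable in
$O(T(x))$ steps, with $n\le T(x)\le n^{O(1)}$. A probabilistic algorithm $A$ {\em
computes} a predicate $F$ if on no input $x$ does it output $1-F(x)$ with
probability above $1/3$. Its {\em time} $p_A(x)$ is the least $t$ such that $A(x)$
outputs $F(x)$ within $t$ steps with probability at least $2/3$; it is $\infty$ if
there is no such $t$. The class BPTIME$(T)$ consists of the predicates computable
with $p_A=O(T)$.

A polynomial time function is {\em one-way} if every probabilistic polynomial
time algorithm inverts it, on the image of a random $\kappa$-bit string, with
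probability $\kappa^{-\omega(1)}$. It is {\em non-uniformly} one-way if the same
holds for circuits of polynomial size. An {\em auxiliary-input} one-way function
is a weaker object. It has a second argument $z$, known to the adversary, and
each adversary is required to fail only for infinitely many $z$. Such functions
exist if ${\rm SZK}\not\subseteq{\rm BPP}$ [Ostrovsky 91, Ostrovsky Wigderson 93],
for instance if graph isomorphism or quadratic residuosity is outside BPP.

A {\em generator} is a polynomial time map $G$ that takes $\kappa$-bit {\em seeds}
to $(\kappa+1)$-bit strings. If $G(s)=(s',b)$, let $G^*(s)$ be the infinite sequence
$b\,G^*(s')$. A {\em test} is a probabilistic algorithm that reads a prefix of a
sequence, its {\em challenge}. Its {\em advantage} is the absolute difference
between the probabilities of accepting $G^*(s)$, for a uniform $s$, and of accepting
a uniform sequence. We use two published results.

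\begin{fact}[{[H\aa stad et al.\ 99]}, with the iteration of {[Blum Micali 84, Yao 82]}]
If one-way functions exist, there is a generator against which every test running
in time $\kappa^{O(1)}$ has advantage $\kappa^{-\omega(1)}$. Non-uniformly one-way
functions give the same against circuits of size $\kappa^{O(1)}$. Auxiliary-input
one-way functions give generators $G_z$, $|z|=\kappa$, such that for every $c$,
every polynomial time test that is given $z$ has advantage below $\kappa^{-c}$ for
infinitely many $z$.
\end{fact}

\begin{fact}[{[Sudan Trevisan Vadhan 01]}]
There are a constant $c_1\ge4$ and a probabilistic algorithm with the following
property. Let $\F$ be a field of size $q\ge c_1d/\alpha^2$. Given an oracle
$g:\F^m\to\F$, the algorithm outputs a list of probabilistic oracle machines. It and
the machines run in time polynomial in $m,d,q,1/\alpha$. Suppose a polynomial $f$ of
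total degree $\le d$ agrees with $g$ on a fraction $\ge\alpha$ of $\F^m$. Then, with
probability $\ge1/2$, some machine of the list, with oracle $g$, outputs $f(u)$ with
probability $\ge2/3$ on every input $u$.
\end{fact}

\section*{Formulation of the Theorems.}

A generator reduces the coins of an algorithm to a seed of $n^\varepsilon$ bits.
Trying all seeds takes time $2^{n^\varepsilon}$. On a random input this search can
be avoided:

\begin{thr} Suppose one-way functions exist. There is an absolute constant $c_0$
such that the following holds for every $\delta>0$ and every probabilistic
algorithm $M$ that always halts within a bound $T(n)$. A deterministic algorithm,
in time $O(T(n)\,n^{c_0\delta})$, maps each input $x$ to a list of coin sequences.
For all large $n$ and all but a fraction $n^{-\delta}$ of the inputs of length $n$,
the share of the list on which $M(x)$ accepts is within $n^{-\delta}$ of the
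probability that $M(x)$ accepts. \end{thr}

A small $\delta$ gives the overhead $n^\varepsilon$. A large $\delta$ puts every
problem of BPP, with or without a promise, into deterministic polynomial time
outside a set of any prescribed inverse polynomial density. Suppose $M$ searches for
a solution and verifies it, or is a zero-error algorithm. Then the deterministic
algorithm never errs either; it only gives up on the exceptional inputs.

Very little of the input needs to be random. Following [Levin 86], call
distributions $\mu_n$ on $\{0,1\}^n$ {\em P-computable} if
$\mu^*(x)\edf\sum_{x'<x}\mu_n(x')$ is a dyadic rational computable in polynomial time.

\begin{thr} Let $0<\gamma\le1$. Theorem 1 remains valid in the following settings.
\begin{enumerate}
\item The last $\lceil n^\gamma\rceil$ bits of the input are uniform and the rest
are fixed arbitrarily. Here non-uniformly one-way functions are assumed. One
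deterministic algorithm serves all choices of the fixed bits.
\item The input has a P-computable distribution with $\mu_n(x)\le2^{-n^\gamma}$ for
all $x$. Here the deterministic algorithm is allowed polynomial time.
\end{enumerate}\end{thr}

Theorem 1 yields a Compression Theorem for probabilistic time. The hard predicate
is computed deterministically and on all inputs.

\begin{thr} Suppose one-way functions exist. For every bound $T(x)$ and every
$\varepsilon>0$ there are $\delta>0$ and a predicate $F$ such that:
\begin{enumerate}
\item $F$ is computable deterministically in time $O(T(x)\,n^\varepsilon)$, and
\item every probabilistic algorithm $A$ computing $F$ has $p_A(x)>T(x)$ on all but a
fraction $n^{-\delta}$ of the inputs of each sufficiently large length $n$.
\end{enumerate}\end{thr}

For the ordinary hierarchy a worst-case assumption suffices:

\begin{thr} Suppose auxiliary-input one-way functions exist, for instance because
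${\rm SZK}\not\subseteq{\rm BPP}$. Then
${\rm DTIME}(n^{k+\varepsilon})\not\subseteq{\rm BPTIME}(n^k)$ for all $k\ge1$ and
$\varepsilon>0$. So the hierarchies of polynomial time bounds are strict for
two-sided, one-sided and zero error. \end{thr}

If ${\rm NP}\subseteq{\rm BPP}$, then ${\rm BPP}\ne{\rm BPTIME}(n^k)$ as well, since
BPP then contains the polynomial hierarchy, where one can diagonalize. Thus BPP can
collapse to a fixed polynomial time only if NP is hard while all auxiliary-input
one-way functions can be inverted.

All four theorems are conditional. They do not give ${\rm P}={\rm BPP}$, and they do
not cover arbitrary samplable distributions. The exceptional set in Theorem 3 is
sparse rather than finite. We do not extend the converse theorems of [Levin 96].

\section*{Proofs.}

The seed for $M$ cannot simply be copied from the input, which $M$ reads too. We
form it from values of a hard function at points copied from the input. The
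function must be too hard for $M$ and yet easy for us. We look for it in a chain
$f_0,\dots,f_v$. Here $f_0$ is easy, each member is computed by two calls to the
previous one, and $f_v$ breaks the generator. If the seeds formed from $f_j$ are bad
for $M$, then $M$ can be used to compute $f_j$, and so $f_{j+1}$, at a cost that does
not grow with $j$. This cannot continue up to $f_v$. So some $f_j$ is both easy and
good. The search for it uses coins, but can only return one of $v+1$ fixed
functions. This is why its coins may safely be generated from the input.

\paragraph{Conventions.} Fix a generator $G$. If it has an auxiliary input $z$, all
algorithms receive $z$, and Lemmas 1--3 hold for each $z$ separately. Fix a
polynomial $v=v(\kappa)\ge\kappa$ that bounds the time of $G$ and the time of the
following task: given a string of $2\kappa$ bits, write a 3CNF in $v$ variables that is
satisfiable iff this string is a prefix of some $G^*(s)$.

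Let $\kappa\ge2$, and let $\eta\le1/2$ be the inverse of an integer. The letter $K$
stands for various quantities $O((v/\eta)^c)$ with an {\em absolute} constant $c$. The
factor in $O$ may depend on the fixed machines involved. So $t$ bits of $G^*(s)$ take
time $tK$.

Fact 1 also applies to tests that take a parameter of $O(\log\kappa)$ bits. Indeed,
suppose some value of the parameter gives advantage $\kappa^{-c}$. A test without a
parameter can estimate, by sampling, the signed difference of the two acceptance
probabilities for every value. It then runs the best one, complemented if necessary.
Its advantage is at least $\kappa^{-c}/2$ for large $\kappa$.

\paragraph{Polynomials.} Put
\[ N\edf(2v)^3,\quad m\edf N+2v,\quad d\edf4N+2v,\quad
   \rho\edf\eta/\kappa,\quad \alpha\edf\rho^3/16 .\]
Let $\F$ be the field of size $q=2^\ell$, where $\ell$ is the least integer with
$q\ge c_1d/\alpha^2$. Then $q\le K$, so $\F$ can be constructed by exhaustive search. We
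identify $\F$ with $\{0,1\}^\ell$, and $\langle\cdot,\cdot\rangle$ is the inner product
modulo 2.

A point of $\F^m$ is written $u=(a,\xi,\zeta)$, with $\xi,\zeta\in\F^v$ and one coordinate
$a_C$ for each of the $N$ triples $C$ of literals in $\zeta_1,\dots,\zeta_v$. Let
$\overline C(\zeta)$ be the product of three factors $\zeta_i$ or $1+\zeta_i$ that equals
1 on the Boolean points falsifying the clause $C$, and 0 on the other Boolean points.
As in [Lund et al.\ 92], define a chain of partial sums:
\[ f_0\edf\prod_C\bigl(1+a_C\overline C(\zeta)\bigr)\prod_{i\le v}(1+\zeta_i+\zeta_i\xi_i),
\qquad f_j\edf f_{j-1}|_{\zeta_j=0}+f_{j-1}|_{\zeta_j=1}\quad(1\le j\le v). \]
All $f_j:\F^m\to\F$ have total degree at most $d$, and $f_0$ is computable in time $K$.
Let $a$ be the incidence vector of a 3CNF. Then $f_v(a,\xi,0)$ is the sum, over its
satisfying assignments $\zeta$, of the monomials $\prod_{i:\zeta_i=1}\xi_i$. This sum is
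0 if the formula is unsatisfiable. Otherwise it is nonzero at a uniform $\xi$ with
probability at least $1-v/q\ge3/4$.

\paragraph{Seeds.} Put $\lambda\edf\kappa+\kappa(m+1)\ell$. We read a string
$y\in\{0,1\}^\lambda$ as $(s_0,u_1,e_1,\dots,u_\kappa,e_\kappa)$, where $s_0$ is a seed,
$u_i\in\F^m$ and $e_i\in\F$. Each function $f:\F^m\to\F$ turns $y$ into a seed
\[ h_f(y)\edf\bigl(\langle f(u_1),e_1\rangle,\dots,\langle f(u_\kappa),e_\kappa\rangle\bigr). \]
Let $B(w,y,r)$ be a probabilistic algorithm that is stopped after $t\ge|w|$ steps, where
$|r|=t$. Its acceptance will mean that the coins $r$ are bad for $y$. All algorithms
below receive $w,t,\kappa,\eta$ as parameters. Let $B'(y,s)$ be $B$ with the first $t$ bits
of $G^*(s)$ as $r$. For independent uniform $y,s$ put
\[ p\edf\Pr[B'(y,s)\mbox{ accepts}],\qquad \beta(f)\edf\Pr[B'(y,h_f(y))\mbox{ accepts}]. \]
A {\em program} is a string of data that one fixed deterministic routine uses to
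compute a function $\F^m\to\F$.

\begin{lem} A probabilistic procedure with an oracle $f:\F^m\to\F$ takes time $tK$, makes
$K$ queries, and outputs a program that uses no oracle. The length and running time of
the program are at most $tK$, whatever the oracle and the coins. If $f$ has degree $\le d$
and $\beta(f)-p\ge\eta/2$, then with probability at least $1-\eta/(8v)$ the program
computes $f$ on all of $\F^m$. \end{lem}

\noindent{\bf Proof.} {\em Prediction} [Yao 82]. Let $i\le\kappa$. Let $\omega$ consist of
uniform values for all of $y$ except $(u_i,e_i)$, for bits $b_i,\dots,b_\kappa$, and for
the coins of $B$. Ask the oracle for the first $i-1$ bits $h_1,\dots,h_{i-1}$ of $h_f(y)$
and store them with $\omega$; they do not depend on $(u_i,e_i)$. Define $Q_{i,\omega}(u,e)$
as follows. Put $(u_i,e_i)=(u,e)$ and run $B'$ on $y$ and the seed
$(h_1,\dots,h_{i-1},b_i,\dots,b_\kappa)$. Output $b_i$ if it accepts and $1-b_i$ otherwise.

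Let $H_i$ be the probability that $B'$ accepts when the first $i$ bits of the seed are
those of $h_f(y)$ and the others are uniform. Then $H_0=p$ and $H_\kappa=\beta(f)$.
Conditioning on whether $b_i$ equals the $i$-th bit of $h_f(y)$ gives
\[ \Pr_{\omega,u,e}\bigl[Q_{i,\omega}(u,e)=\langle f(u),e\rangle\bigr]=\tfrac12+H_i-H_{i-1}. \]
For some $i$ this is at least $\frac12+\rho/2$.

{\em Decoding} (cf.\ [Goldreich Levin 89]). For $\varphi\in\F$ let $\widehat Q(u,\varphi)$
be the average over $e$ of $(-1)^{Q_{i,\omega}(u,e)+\langle\varphi,e\rangle}$. For the above
$i$, the mean of $\widehat Q(u,f(u))$ over $\omega,u$ is at least $\rho$. So
$\widehat Q(u,f(u))\ge\rho/2$ with probability at least $\rho/2$. By Parseval's identity,
for each $u$ at most $4/\rho^2$ elements $\varphi$ have $\widehat Q(u,\varphi)\ge\rho/2$. For
$k\le4/\rho^2$ let $g_{i,\omega,k}(u)$ be the $k$-th of them, or 0 if there is none. It is
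computable from the stored data in time $tK$, by trying all $e$ and $\varphi$. For some $k$,
\[ \Pr_{\omega,u}[g_{i,\omega,k}(u)=f(u)]\ge\rho^3/8=2\alpha . \]
Hence, with probability at least $\alpha$ over $\omega$, the function $g_{i,\omega,k}$ agrees
with $f$ on a fraction $\ge\alpha$ of the points.

A {\em trial} draws $\omega$ for every $i$ and applies Fact 2 to $g_{i,\omega,k}$ for every
$k$. It replaces each resulting machine by the most frequent answer of $O(m\ell)$ runs,
whose coins are drawn once and stored. The programs so obtained are the {\em candidates}.
By Hoeffding's inequality and a union bound over the $q^m$ inputs, a machine that
computes $f$ gives an everywhere correct candidate with probability $\ge1/2$. So a trial
produces such a candidate with probability at least $\alpha/4$. Put $\eta'=\eta/(24v)$.
After $O(\alpha^{-1}\log(1/\eta'))$ trials we have one, except with probability $\eta'$.

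{\em Selection and correction} [Beaver Feigenbaum 90, Lipton 91]. Compare every candidate
with the oracle at $K$ uniform points, and keep the first one that agrees at all of them.
If there is none, output a program for 0. Except with probability $\eta'$, every candidate
that is wrong on more than a fraction $1/(3(d+1))$ of $\F^m$ is discarded.

Now draw and store $O(m\ell+\log(1/\eta'))$ uniform directions $u'\in\F^m$. On input $u$,
the final program evaluates the kept candidate at $u+\tau u'$, for $d+1$ fixed distinct
nonzero $\tau\in\F$, and interpolates to $\tau=0$. It returns the most frequent result over
all directions. Each point $u+\tau u'$ is uniform, so each direction gives $f(u)$ with
probability $\ge2/3$. By Hoeffding's inequality and a union bound, the program is right for
all $u$, except with probability $\eta'$.

The total probability of failure is at most $3\eta'=\eta/(8v)$. The program only contains
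stored constants and calls $B'$ at most $K$ times. \qed

The next lemma says that an event which is rare for random coins stays rare for certain
coins computed from $y$, even though $B$ sees $y$.

\begin{lem} There are a deterministic algorithm $R$ and $2v+4$ tests, all running in time
$tK$, with the following property. Suppose that $B(w,y,r)$ accepts with probability
$\le\eta/4$ for independent uniform $y,r$, and that none of the tests has advantage above
$\eta/4$. Then $B(w,y,R(y))$ accepts with probability at most $4(v+1)\eta$ for a uniform
$y$. \end{lem}

\noindent{\bf Proof.} {\em The learner.} We first define a probabilistic algorithm
$\Lambda$. It starts with a program $P_0$ for $f_0$. For $j=0,\dots,v-1$ it applies Lemma 1
with $P_j$ as the oracle, obtains a program $P_j'$, and sets
\[ P_{j+1}\edf P'_j|_{\zeta_{j+1}=0}+P'_j|_{\zeta_{j+1}=1}. \]
Since $P'_j$ does not call $P_j$, the lengths and times of these programs have a common
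bound $tK$. Next, $\Lambda$ estimates each $\beta(P_j)$, $j\le v$, from
$O(\eta^{-2}\log(v/\eta))$ samples. Except with probability $\eta/8$, all estimates err by
less than $\eta$. Finally it {\em selects} the least $j$ whose estimate is below $2\eta$, or
$v$ if there is none. For all coins, $\Lambda$ takes time $tK$.

{\em The algorithm.} $R(y)$ runs $\Lambda$ with $G^*(s_0)$ as its coins. If $j$ is selected,
$R$ outputs the first $t$ bits of $G^*(h_{P_j}(y))$.

{\em The learner with true coins.} The first test runs $B$ on a uniform $y$, with the
challenge as $r$. Its advantage is at most $\eta/4$, so $p\le\eta/2$. Let $j^*$ be the least
$j<v$ with $\beta(f_j)<\eta$, or $v$ if there is none. For $j<j^*$ we have
$\beta(f_j)-p\ge\eta/2$. So Lemma 1 and induction give, for true coins,
\begin{equation}
\Pr[\,P_j\mbox{ computes }f_j\mbox{ for all }j\le j^*\,]\ge1-\eta/8 .
\end{equation}

The second test reads $2\kappa$ bits of the challenge. It writes the 3CNF stating that they
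begin some $G^*(s)$; let $a$ be its incidence vector. It runs $\Lambda$ with its own coins,
draws $\xi$, and accepts if $P_v(a,\xi,0)\ne0$. Suppose $j^*=v$. By (1), this test accepts
$G^*(s)$ with probability $\ge3/4-\eta/8$, and a uniform sequence with probability
$\le2^{-\kappa}+\eta/8$. Its advantage is then at least $1/2-\eta/4>\eta/4$, contrary to the
assumption. So $j^*<v$ and $\beta(f_{j^*})<\eta$.

Call $j$ {\em good} if $j\le j^*$ and $\beta(f_j)<3\eta$. This property does not depend on
any coins. If the event in (1) holds and the estimates are accurate, then the estimate for
$j^*$ is below $2\eta$, and the selected $j$ is good. So with true coins $\Lambda$ selects a
good $j$, except with probability $\eta/4$.

{\em The learner with generated coins.} For $j\le v$ let $E_j$ be the following event,
which depends on $y$. The run of $\Lambda$ on $G^*(s_0)$ selects $j$, and either $j$ is not
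good or $P_j(u_i)\ne f_j(u_i)$ for some $i$. We bound $\Pr[E_j]$ using two more tests for
each $j$. Both run $\Lambda$ with the challenge as its coins.

The first of them accepts if $j$ is selected. If $j$ is not good, it accepts a uniform
sequence with probability $\le\eta/4$. So in this case $\Pr[E_j]\le\eta/2$.

The other runs $\Lambda$ a second time, with its own coins, and obtains programs
$\widetilde P_j$. It draws $u_1,\dots,u_\kappa$. It accepts if the first run selected $j$ and
$P_j(u_i)\ne\widetilde P_j(u_i)$ for some $i$. Let $j$ be good. By (1), applied to both runs,
this test accepts a uniform sequence with probability $\le\eta/4$. In $y$, the points $u_i$
are independent of $s_0$. So, by (1) for the second run, the test accepts $G^*(s_0)$ with
probability $\ge\Pr[E_j]-\eta/8$. Hence in this case $\Pr[E_j]\le5\eta/8$.

{\em Conclusion.} If no $E_j$ occurs, then $R(y)$ consists of the first $t$ bits of
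$G^*(h_{f_j}(y))$ for some good $j$. That $j$ depends on $y$, so we sum over all its values:
\[ \Pr[B(w,y,R(y))\mbox{ accepts}]\le\sum_{j\le v}\Pr[E_j]+\sum_{j\ \rm good}\beta(f_j)
   \le4(v+1)\eta . \]
\qed

\begin{lem} Let $M(w,x)$ and $S(w,y)$ be probabilistic algorithms that halt within
$T\ge|w|$ steps. Let $\theta$ be the inverse of a positive integer and
$\eta\edf\theta/(16(v+1))$. There are a deterministic algorithm, which maps $y$ to a list of
coin sequences, and $2v+4$ tests. All take $w,T,\kappa,\theta$ as parameters and run in time
$TK$. Suppose no test has advantage above $\eta/4$. Let $y$ be uniform and $x=S(w,y)$. Then,
with probability at least $1-\theta/2$, the share of the list on which $M(w,x)$ accepts is
within $\theta$ of the probability that $M(w,x)$ accepts. \end{lem}

\noindent{\bf Proof.} Let $B(w,y,r)$ draw $x=S(w,y)$ and cut from $r$ a list of
$L=O(\theta^{-2}\log(1/\eta))$ coin sequences of length $T$. It computes the share of them on
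which $M(w,x)$ accepts. It does the same for $L$ fresh sequences, and accepts if the two
shares differ by more than $\theta/2$. This takes time $t=TK$.

For uniform sequences, a share is within $\theta/4$ of the true probability, except with
probability $\eta/8$. So $B$ accepts a uniform $r$ with probability $\le\eta/4$. Apply Lemma 2
and output the list cut from $R(y)$. Whenever its share errs by more than $\theta$, $B$ accepts
with probability $\ge1/2$ over the fresh sequences. So this happens with probability at most
$8(v+1)\eta=\theta/2$. \qed

\paragraph{Proof of Theorem 1.} We may assume that $\delta$ is rational. Take $G$ from Fact 1.
Put $\theta=1/\lceil n^\delta\rceil$ and $\kappa=\lceil n^\sigma\rceil$. Note that
$\lambda=O(v^4\log n)$. So we can choose a rational $\sigma\in(0,1)$ so small that
$v\le n^\delta$ and $\lambda\le n/2$ for large $n$. Then $K=n^{O(\delta)}$, with an absolute
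constant in the exponent.

Apply Lemma 3 with $w=n$, where $S$ appends $n-\lambda$ fresh bits to $y$. Then $x$ is uniform
and $y$ is its prefix, so the list is computed from $x$ deterministically in time $T(n)K$.
The tests run in time $\kappa^{O(1)}$. Each is specified by $n$ and its own number, that is, by
$O(\log\kappa)$ bits. Also $\eta\ge\kappa^{-O(1)}$. By Fact 1, for all large $n$ none of them has
advantage above $\eta/4$. \qed

\paragraph{Proof of Theorem 2.} Choose $\sigma$ so that also $\lambda\le n^\gamma/2$.

1. Let $w$ consist of $n$ and the fixed bits. Let $S$ fill the remaining positions with $y$
and fresh bits. For each $w$ the tests are circuits of size $\kappa^{O(1)}$. So for large $n$
their advantages are at most $\eta/4$, for all $w$ at once.

2. Let $S$ extend $y$ by polynomially many fresh bits to a binary fraction $\varphi\in[0,1)$,
with at least as many digits as the values of $\mu^*$. By binary search it finds the $x$ with
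$\mu^*(x)\le\varphi<\mu^*(x)+\mu_n(x)$. This $x$ has distribution $\mu_n$. Let $T$ be a
polynomial that bounds the times of $M$ and $S$. The deterministic algorithm uses the first
$\lambda$ digits of $\mu^*(x)$ in place of $y$. They differ from $y$ only if the interval of $x$
has a multiple of $2^{-\lambda}$ in its interior. There are at most $2^\lambda$ such $x$, and
their total probability is at most $2^{\lambda-n^\gamma}\le\theta/2$ for large $n$. \qed

\paragraph{Proof of Theorem 3.} List all probabilistic machines $M_1,M_2,\dots$ so that one
fixed machine simulates $\tau\ge n$ steps of $M_i$ in time $i^{O(1)}\tau\log\tau$ [Hennie
Stearns 66]. Let $\pi(i,b,x)$ be the probability that $M_i(x)$ outputs $b$ within $T(x)$ steps.

For $w=(n,i,b,\tau)$ define $M(w,x)$ as follows. It spends $O(\tau)$ steps on computing $T(x)$,
and rejects unless it finds that $T(x)\le\tau$. It then simulates $T(x)$ steps of $M_i(x)$ and
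accepts if the output is $b$. We only use $i\le\log n$ and powers of two $\tau\le n^{O(1)}$. So
$w$ has $O(\log n)$ bits, and $M$ takes time $\tau(\log n)^{O(1)}$.

Apply Lemma 3 as in the proof of Theorem 1, with $\theta=1/\lceil n^{2\delta}\rceil$. Let
$\pi'(i,b,x)$ be the resulting share, where $\tau$ is the least power of two $\ge T(x)$. For a
small enough $\delta$, all these shares together are computed in time $O(T(x)n^\varepsilon)$.
Call $x$ {\em typical} if $|\pi'(i,b,x)-\pi(i,b,x)|\le1/10$ for all $i\le\log n$ and both $b$.
There are $O(\log^2n)$ values of $w$ for each $n$. So for large $n$ all but a fraction
$n^{-\delta}$ of the inputs are typical.

We define $F$ by recursion, using the cancellation method of [Rabin 59, Blum 67]. A fixed
search goes through all pairs $(i,x')$. For each it computes $F(x')$ and, by trying all coins,
$\pi(i,1-F(x'),x')$. If this exceeds $1/3$, it {\em cancels} $i$. To compute $F(x)$, run the
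search for $n$ steps; this needs $F$ only on shorter inputs. Then take the least pair $(i,b)$,
in lexicographic order, such that $i\le\log n$ has not been cancelled and $\pi'(i,b,x)\ge1/2$.
Put $F(x)=1-b$, or $F(x)=0$ if there is no such pair. This takes time $O(T(x)n^\varepsilon)$.

Let $M_i$ compute $F$. Then $i$ is never cancelled. Let $n\ge2^i$ be so large that every $j\le i$
that is ever cancelled is cancelled within $n$ steps. Let $x$ be a typical input of length $n$.
Suppose the pair $(j,b)$ chosen for $x$ had $j\le i$. Then $\pi(j,1-F(x),x)\ge0.4$. The search
would eventually cancel $j$, contrary to the choice of $n$. So no pair with $j\le i$ qualifies. In
particular $\pi'(i,F(x),x)<1/2$, whence $\pi(i,F(x),x)<0.6$ and $p_{M_i}(x)>T(x)$. \qed

\paragraph{Proof of Theorem 4.} We may assume that $k$ and $\varepsilon$ are rational. Take the
generators $G_z$ from Fact 1. Put $\theta=1/10$ and $\kappa=\lceil n^\sigma\rceil$ for a small
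rational $\sigma>0$. Read an input $X$ of length $n$ as $(i,z,x)$, where $i$ has
$\lceil\log\log n\rceil$ bits and $z$ has $\kappa$ bits. Let $w=(n,i,z)$. Let $M(w,x)$ simulate
$M_i(X)$ for $\lceil n^{k+\varepsilon/2}\rceil$ steps and accept if it outputs 1. Let $S$ extend
$y$ by fresh bits to a string $x$.

Apply Lemma 3 with the generator $G_z$, taking $y$ from the beginning of $x$. Put $F(X)=1$ iff the
resulting share is below $1/2$. This is a deterministic algorithm for all $X$, and for a small
enough $\sigma$ its time is $O(n^{k+\varepsilon})$.

Suppose some $M_i$ computes $F$ with time $O(n^k)$. Then, for large $n$, the share errs by at least
$1/6$ on {\em every} input $(i,z,x)$. So the conclusion of Lemma 3 fails for every $z$ of length
$\kappa$. For each such $z$, one of the tests therefore has advantage above
$\eta/4\ge\kappa^{-O(1)}$ against $G_z$. Every large $\kappa$ equals $\lceil n^\sigma\rceil$ for some
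$n$. Given $z$, the test is specified by $O(\log\kappa)$ bits. So a single polynomial time test has
inverse polynomial advantage for all long $z$. This contradicts Fact 1.

Finally, zero-error and one-sided time both lie between deterministic and two-sided time, so their
hierarchies are strict too. \qed

\section*{References}
{\small\parindent0pt\parskip2pt

[Ball Chen Tell 25] M. Ball, L. Chen, R. Tell. Towards free lunch derandomization from necessary
assumptions (and OWFs). CCC 2025.

[Barak 02] B. Barak. A probabilistic-time hierarchy theorem for ``slightly non-uniform''
algorithms. RANDOM 2002.

[Beaver Feigenbaum 90] D. Beaver, J. Feigenbaum. Hiding instances in multioracle queries. STACS 1990.

[Blum 67] M. Blum. A machine-independent theory of the complexity of recursive functions. {\em JACM} 14.

[Blum Micali 84] M. Blum, S. Micali. How to generate cryptographically strong sequences of
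pseudo-random bits. {\em SIAM J. Comput.} 13.

[Chen et al.\ 23] L. Chen, Z. Lu, I. Oliveira, H. Ren, R. Santhanam. Polynomial-time
pseudodeterministic construction of primes. FOCS 2023.

[Chen Rothblum Tell 22] L. Chen, R. Rothblum, R. Tell. Unstructured hardness to average-case
randomness. FOCS 2022.

[Chen Tell 21a] L. Chen, R. Tell. Simple and fast derandomization from very hard functions. STOC 2021.

[Chen Tell 21b] L. Chen, R. Tell. Hardness vs randomness, revised: uniform, non-black-box, and
instance-wise. FOCS 2021.

[Fortnow Santhanam 04] L. Fortnow, R. Santhanam. Hierarchy theorems for probabilistic polynomial
time. FOCS 2004.

[Goldreich Levin 89] O. Goldreich, L. Levin. A hard-core predicate for all one-way functions. STOC 1989.

[Goldreich Wigderson 02] O. Goldreich, A. Wigderson. Derandomization that is rarely wrong from short
advice that is typically good. RANDOM 2002.

[H\aa stad et al.\ 99] J. H\aa stad, R. Impagliazzo, L. Levin, M. Luby. A pseudorandom generator from
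any one-way function. {\em SIAM J. Comput.} 28.

[He 25] S. He. A note on a hierarchy theorem for promise-BPTIME. ECCC TR25-004.

[Hennie Stearns 66] F. Hennie, R. Stearns. Two-tape simulation of multitape Turing machines. {\em JACM} 13.

[Impagliazzo Wigderson 01] R. Impagliazzo, A. Wigderson. Randomness vs time: derandomization under a
uniform assumption. {\em JCSS} 63.

[Karpinski Verbeek 87] M. Karpinski, R. Verbeek. Randomness, provability, and the separation of Monte
Carlo time and space. LNCS 270.

[Kinne et al.\ 12] J. Kinne, D. van Melkebeek, R. Shaltiel. Pseudorandom generators, typically-correct
derandomization, and circuit lower bounds. {\em Comput. Complexity} 21.

[Levin 86] L. Levin. Average case complete problems. {\em SIAM J. Comput.} 15.

[Levin 96] L. Levin. Computational complexity of functions. {\em Theor. Comput. Sci.} 157:267--271.
arXiv:1411.3010.

[Lipton 91] R. Lipton. New directions in testing. In {\em Distributed Computing and Cryptography}, AMS.

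[Lu Oliveira Santhanam 21] Z. Lu, I. Oliveira, R. Santhanam. Pseudodeterministic algorithms and the
structure of probabilistic time. STOC 2021. arXiv:2103.08539.

[Lund et al.\ 92] C. Lund, L. Fortnow, H. Karloff, N. Nisan. Algebraic methods for interactive proof
systems. {\em JACM} 39.

[van Melkebeek Pervyshev 07] D. van Melkebeek, K. Pervyshev. A generic time hierarchy with one bit of
advice. {\em Comput. Complexity} 16.

[Ostrovsky 91] R. Ostrovsky. One-way functions, hard on average problems, and statistical
zero-knowledge proofs. Structure in Complexity Theory 1991.

[Ostrovsky Wigderson 93] R. Ostrovsky, A. Wigderson. One-way functions are essential for non-trivial
zero-knowledge. ISTCS 1993.

[Rabin 59] M. Rabin. Speed of computation of functions and classification of recursive sets. Third
Convention of Scientific Societies, Israel.

[Sudan Trevisan Vadhan 01] M. Sudan, L. Trevisan, S. Vadhan. Pseudorandom generators without the XOR
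lemma. {\em JCSS} 62.

[Trevisan Vadhan 07] L. Trevisan, S. Vadhan. Pseudorandomness and average-case complexity via uniform
reductions. {\em Comput. Complexity} 16.

[Yao 82] A. Yao. Theory and applications of trapdoor functions. FOCS 1982.
\par}
\end{document}
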